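# Wandering domains over every non-archimedean local field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the no wandering domains conjecture for non-archimedean local fields. For every prime $p$ we construct polynomials over $\mathbb Q_p$ and over $\mathbb F_p((T))$ with wandering Fatou components. In characteristic zero we also determine the possible degrees: some polynomial of degree $D$ over a finite extension of $\mathbb Q_p$ has a wandering domain if and only if $D>p$.

## 1. Introduction

Let $K$ be a finite extension of $\mathbb Q_p$ or of $\mathbb F_p((T))$, and let $\mathbb C_K$ be its completed algebraic closure.

Fan, Fan, Liao and Wang [6] decomposed the dynamics of a degree one map on $\mathbb P^1(\mathbb Q_p)$ into minimal pieces. Fan, Liao, Nie and Wang [7] obtained a global decomposition for sub-hyperbolic maps of higher degree over $p$-adic fields. Such descriptions of the Fatou set rest on the absence of *wandering domains*, that is, of Fatou components that are not preperiodic. Over $\mathbb C$ their absence is Sullivan's theorem. The analogue over local fields has been open since the work of Benedetto [1] and Rivera-Letelier [11]; see also [12] and [5, §17].

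**Conjecture.** *A rational map of degree at least $2$ with coefficients in $K$ has no wandering domain in $\mathbb P^1(\mathbb C_K)$.*

The main previous results are as follows.

* **Benedetto's theorem** ([1, Theorem 1.2], [5, §17]). In characteristic $0$, the conjecture holds for maps with no wild recurrent critical point in the Julia set. In characteristic $p$, it holds for maps with no wild critical point in the Julia set. Here *wild* means that $p$ divides the local degree. Trucco [14] proved a related theorem for tame polynomials.
* Rivera-Letelier [12] showed that wild recurrent critical points do occur over $\mathbb Q_p$.
* Over the field $\mathbb C_K$, which is not locally compact, Benedetto [2, 3] found polynomials of degree $p+1$ with wandering domains. Further examples appear in [8, 10, 13, 15]. None of these constructions gives a map defined over a local field.

We show that the conjecture is false for every $K$.

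**Theorem A.** *Let $p$ be a prime and $D\ge2$. There is a polynomial of degree $D$ over a finite extension of $\mathbb Q_p$ with a wandering domain if and only if $D>p$.*

*For $D>p$ the polynomial can be chosen to have infinitely many grand orbits of wandering domains. Its coefficients can be taken in $\mathbb Q_p$, except that for $p=2$ and $D\in\{3,4\}$ we take them in $\mathbb Q_2(2^{1/15})$.*

For example, for each odd $p$ there are $a,c\in1+p\mathbb Z_p$ such that
$$f(z)=c+\frac{z^p(1-z)}{p^p\,a}$$
has a wandering domain.

**Theorem B.** *For every prime $p$ there is a polynomial over $\mathbb F_p((T))$ with a wandering domain that meets $\mathbb F_p((T))$.*

The domains in Theorem A meet a finite extension $L$ of $\mathbb Q_p$. They give balls of Fatou points in $\mathbb P^1(L)$ whose orbits accumulate on the Julia set, so the decomposition of [7] does not extend to all polynomials. We do not claim that these domains meet $\mathbb Q_p$ itself, or that the coefficients can be taken in a number field.

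**Method.** For Theorem A we make the return maps near a wild critical point look alike at all scales. In the example above they resemble $1+z^p/p$ on $|z|^p\le|p|$. Such a map covers a larger disk, yet it contracts small disks. This contraction lets a small disk move to deeper and deeper scales. Each change of scale requires a $p$-th root, which would normally enlarge the field. We instead take the root as a new parameter and solve for the old parameter. Since Frobenius has zero derivative, this change of parameter is a contraction defined over $K$.

The use of wild contraction to trap a disk is due to Benedetto [2]. Renormalization with one critical and one univalent branch is familiar from Fibonacci maps [9, 15]. Theorem B uses a different mechanism, based on a preperiodic critical point.

## 2. A criterion for wandering

Write $\mathbb D=\{z\in\mathbb C_K:|z|\le1\}$. We use the following standard facts about a nonconstant power series $h$ converging on a closed disk $B$ with radius in $|\mathbb C_K^\times|$ [4, Chapter 3]. The image $h(B)$ is such a disk. The map $B\to h(B)$ has a degree, which is multiplicative under composition. Every such subdisk of $h(B)$ is the image of such a subdisk of $B$.

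Let $f$ be a polynomial of degree at least $2$, and let $\mathcal K(f)$ be the set of points with bounded orbit. All other orbits tend to $\infty$. The Julia set $J(f)$ is the boundary of $\mathcal K(f)$. The bounded Fatou components, in the Berkovich sense of [4], are open disks contained in $\mathcal K(f)$.

For $x$ in the interior of $\mathcal K(f)$, let $W(x)$ be the largest disk with $x\in W(x)\subset\mathcal K(f)$. These disks are open and closed, and they partition the interior of $\mathcal K(f)$. Also $f(W(x))\subset W(f(x))$, and $W(x)$ contains the Fatou component of $x$.

**Lemma 1.** *Suppose $0\in J(f)$. Let $B$ be a disk with $\sup_B|f^{t_i}|\to0$ for some sequence $t_i\to\infty$. Then for each $x\in B$ the disks $W(f^n(x))$, $n\ge0$, are pairwise disjoint. In particular $x$ lies in a wandering domain and is not attracted to an attracting cycle.*

*Proof.* No orbit starting in $B$ tends to $\infty$, so $B\subset\mathcal K(f)$. If two of the disks $W(f^n(x))$ coincided, the orbit of $x$ would lie in finitely many of them. Their union is closed, so it would contain $0$. This contradicts $0\in J(f)$. ∎

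## 3. Schemes and the reduction of Theorem A

In Sections 3–5, $K=\mathbb Q_p(\pi)$ with $\pi^e=p$. Its ring of integers is $\mathcal O$, its residue field is $\mathbb F_p$, and $v(\pi)=1$. Fix a power $d>1$ of $p$, so that $d=\pi^{v(d)}$.

A **scheme** is an eventually periodic sequence of integer tuples $(A_k,M_k,\ell_k,m_k,n_k)_{k\ge0}$, with $A_k,M_k,\ell_k\ge1$, with $m_k,n_k\ge0$ and with $m_k\ne n_k$, that satisfies the following conditions. Put $j_k=\min(m_k,n_k)$.

* **(S1)** For all $k$,
$$d\ell_k=A_k+j_kM_k,\qquad A_{k+1}=\ell_k+(m_k-j_k)M_k,\qquad M_{k+1}=\ell_k+(n_k-j_k)M_k-v(d).$$
* **(S2)** $p\nmid j_k+1$ for $k\ge0$, and $M_k>e/(p-1)$ for $k\ge1$.
* **(S3)** $A_0=M_0$ and $\ell_0>v(d)$.
* **(S4)** For infinitely many $k$, both $m_k\ge1$ and $A_k<d\,v(d)$.

Put $\chi_k=\min(m_k,1)$.

**Theorem 2.** *Fix a scheme and a polynomial $E\in\mathcal O[z]$ with $E(0)=1$, $E(1)=0$ and $E'(1)\in\mathcal O^\times$. There are $a\in1+\pi\mathcal O$ and $c\in\chi_0+\pi\mathcal O$ such that*
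$$f(z)=c+\frac{z^dE(z)}{\pi^{A_0}a}$$
*has infinitely many grand orbits of wandering domains.*

*Proof of Theorem A from Theorem 2.* Direct substitution shows that the following are schemes. In each, the bracketed part repeats forever.

1. For $p$ odd, $d=p$, $e=1$:
$$(p,p,2,2,1),\quad(p+2,1,2,p-1,p-2),\quad(3,1,1,p-3,2p-4),\quad\big[(1,p-1,1,1,2)\big].$$
2. For $p=2$, $d=4$, $e=1$:
$$(16,16,4,1,0),\quad(20,2,6,3,2),\quad(8,4,4,2,3),\quad\big[(4,6,4,4,2),\ (16,2,4,0,2)\big].$$
3. For $p=2$, $d=2$, $e=15$:
$$(4,4,34,30,16),\quad(90,19,45,1,0),\quad(64,30,32,0,1),$$
$$\big[(32,47,16,0,1),\ (16,48,8,0,1),\ (8,41,4,0,1),\ (4,30,32,2,3)\big].$$

Taking $E=(1-z)(1+pz)^{D-d-1}$ gives every degree $D\ge d+1$. This proves the existence statements.

Conversely, suppose that $f$ has degree $D\le p$ and has a finite wild critical point. Then $D=p$, and $f$ is affinely conjugate to $z^p+c$. If $|c|\le1$, the critical point $0$ lies in the invariant disk $\mathbb D$. If $|c|>1$, it escapes. So no polynomial of degree at most $p$ has a wild critical point in its Julia set, and Benedetto's theorem excludes wandering domains. ∎

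We now fix a scheme and $E$. Let $q_0$ be an eventual period of the scheme. Put
$$\alpha_k=\pi^{A_k},\quad\nu_k=\pi^{M_k},\quad\lambda_k=\pi^{\ell_k},\quad\beta_k=\lambda_0\cdots\lambda_{k-1},\quad P_k(z)=z^dE(\beta_kz),$$
with $\beta_0=1$. When $k$ is fixed we omit it, and we mark objects of level $k+1$ by a tilde. Then (S1) and the definition of $P_k$ give
$$\lambda^d=\alpha\nu^j,\qquad\tilde\alpha=\lambda\nu^{m-j},\qquad d\tilde\nu=\lambda\nu^{n-j},\qquad P(\lambda z)=\lambda^d\tilde P(z).\tag{1}$$
By (S3),
$$P_k\in z^d+d\pi z^{d+1}\mathcal O[z]\qquad(k\ge1).\tag{2}$$

## 4. Renormalization

### 4.1 A group of power series

Let $R=\mathcal O[[s,t]]$, with maximal ideal $\mathfrak M=(\pi,s,t)$. Extend $v$ to $R$ as the $\pi$-adic valuation. Elements of $R$ are functions on the parameter space $\Omega=\pi\mathcal O\times\pi\mathcal O$, which we give the maximum norm. Let
$$\mathcal G=\Big\{h=\sum_{i\ge1}h_iz^i\in R[[z]]\ :\ h_1\in R^\times,\ \ v(h_i)\ge\frac{i-1}{p-1}\Big\}.$$
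This is a group under composition. Indeed, give $h_l$ weight $l-1$. Then the coefficient of $z^i$ in a composite or an inverse is an integer polynomial of weight $i-1$ in the given coefficients and $h_1^{-1}$.

The following properties follow directly from the definition.

* **(G1)** Each $h\in\mathcal G$ converges at every $x\in R$, and $h\equiv h_1z\pmod\pi$.
* **(G2)** For $x\in R$ and $0\ne\mu\in\mathcal O$, the series
$$h_{x,\mu}(z)=\frac{h(x+\mu z)-h(x)}{\mu}=\sum_{i\ge1}\mu^{i-1}\Big(\sum_{l\ge i}\binom li h_lx^{l-i}\Big)z^i$$
belongs to $\mathcal G$ and is congruent to $h$ modulo $\pi$.
* **(G3)** Evaluation, composition, inversion and $(h,x)\mapsto h_{x,\mu}$ preserve coefficientwise congruences modulo $\mathfrak M^N$. The set $\mathcal G$ has finitely many classes modulo $\mathfrak M^N$.
* **(G4)** At each parameter in $\Omega$, each $h\in\mathcal G$ specializes to an isometric bijection of $\mathbb D$.

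**Lemma 3.** *For $k\ge1$ and $\xi\in R^\times$, the polynomial*
$$Q(z)=\frac{P_k(\xi+\nu_kz)-P_k(\xi)}{d\nu_k}$$
*belongs to $\mathcal G$, and $Q\equiv\xi^{d-1}z\pmod\pi$.*

*Proof.* By (2), the coefficient of $z^i$ lies in $d^{-1}\binom di\xi^{d-i}\nu_k^{i-1}+\pi\nu_k^{i-1}R$. We have
$$v\Big(d^{-1}\binom di\Big)\ge-v(i)\ge-\frac{e(i-1)}{p-1}.$$
Finally, (S2) gives $M_k-e/(p-1)\ge1/(p-1)$. ∎

We use Hensel's lemma in the following form. Let $S$ be a complete Noetherian local ring and let $F\in S[[s,t]]^2$. Suppose that, modulo the maximal ideal, $F(0,0)$ vanishes and the Jacobian of $F$ at $(0,0)$ is invertible. Then $F$ has exactly one zero with entries in the maximal ideal.

### 4.2 Families

A **family of level $k$** is a quadruple $X=(c,\zeta,\Phi,\Psi)\in R\times R^\times\times\mathcal G\times\mathcal G$ such that, with $a=\Phi'(0)$ and $b=\Psi'(0)$,
$$c\equiv\chi_k\zeta+t\pmod\pi,\qquad\partial_s(ab^{j_k}\zeta)\in R^\times.\tag{3}$$
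At each parameter it determines two maps $g$ and $\psi$ by
$$\Phi(g(z))=\Phi(c)+\frac{P_k(z)}{\alpha_k},\qquad\psi(z)=\zeta+\nu_k\Psi(z).\tag{4}$$
The map $g$ sends $\Delta_k=\{|z|^d\le|\alpha_k|\}$ onto $\mathbb D$ with degree $d$, and $g(0)=c$. The map $\psi$ is a contraction of $\mathbb D$. They will be a rescaled iterate of $f$ and a rescaled inverse branch of another iterate.

**The initial family.** Put $c_0=\chi_0+t$ and $\Phi_0(z)=(1+s)z$. Then $g_0$ is the restriction of
$$f(z)=c_0+\frac{P_0(z)}{(1+s)\alpha_0}.$$
The polynomial $Q_0(z)=P_0(1+\nu_0z)/\nu_0$ lies in $\mathcal G$ and is congruent to $E'(1)z$ modulo $\pi$. Put
$$\psi_0(z)=1+\nu_0Q_0^{-1}\big((1+s)(z-c_0)\big).$$
Since $\alpha_0=\nu_0$, we have $f\circ\psi_0=\mathrm{id}$. By (G2), $\psi_0=\zeta_0+\nu_0\Psi_0$ with $\Psi_0\in\mathcal G$. Modulo $\pi$ we have $\zeta_0\equiv1$ and $\Psi_0\equiv(1+s)z/E'(1)$. Hence $ab^{j_0}\zeta_0\equiv(1+s)^{j_0+1}/E'(1)^{j_0}$, and (3) follows from (S2). This defines a family $X_0$ of level $0$.

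### 4.3 The renormalization step

**Proposition 4.** *Let $X$ be a family of level $k$. There are a family $\tilde X$ of level $k+1$, in parameters $(\tilde s,\tilde t)$, and a substitution $(s,t)=\sigma(\tilde s,\tilde t)$ by integral power series, with the following properties.*

*The map $\sigma:\Omega\to\Omega$ has Lipschitz constant at most $|\pi|$. At corresponding parameters,*
$$g(\lambda z)=\psi^m(\lambda\tilde g(z))\quad(z\in\tilde\Delta),\qquad g(\lambda\tilde\psi(z))=\psi^n(\lambda z)\quad(z\in\mathbb D).\tag{5}$$

Here $\psi^i$ denotes the $i$-th iterate. Note that $\lambda\mathbb D\subset\Delta$ by (1).

*Proof.* **Iterates of $\psi$.** Put $z_i=\psi^i(0)\in R$. Then $z_0=0$, and $z_i\equiv\zeta\pmod\pi$ for $i\ge1$. Define elements of $\mathcal G$ by
$$\Theta_0=\Phi,\qquad\Theta_{i+1}=(\Theta_i)_{\zeta,\nu}\circ\Psi,\qquad H_i=(\Theta_i)_{0,\lambda}.$$
By induction, $\Phi(\psi^i(z))=\Phi(z_i)+\nu^i\Theta_i(z)$. Therefore
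$$\Phi(\psi^i(\lambda z))=\Phi(z_i)+\lambda\nu^iH_i(z),\qquad H_i\equiv\Theta_i\equiv ab^iz\pmod\pi.\tag{6}$$
Put $\Lambda=\Theta_j(z_{n-j})-\Theta_j(z_{m-j})$. Exactly one of $n-j$ and $m-j$ is zero, so
$$\Phi(z_n)-\Phi(z_m)=\nu^j\Lambda,\qquad\Lambda\equiv\pm ab^j\zeta\pmod\pi.\tag{7}$$

**The substitution.** Let $\omega\in\{1,\dots,p-1\}$ be congruent to $\Lambda$ modulo $\mathfrak M$. Set
$$\tilde\zeta=\omega+\tilde s,\qquad\tilde c=\tilde\chi\tilde\zeta+\tilde t.$$
Consider the following equations for $(s,t)$ over $\mathcal O[[\tilde s,\tilde t]]$:
$$\Phi(c)=\Phi(z_m)+\lambda\nu^mH_m(\tilde c),\qquad\tilde P(\tilde\zeta)=\Lambda-\lambda\nu^{m-j}H_m(\tilde c).\tag{8}$$
By (2) and (3), their reductions modulo $\pi$ are
$$a(s,t)\,t=0,\qquad\omega+\tilde s^{\,d}=\Lambda(s,t).\tag{9}$$
These hold at the origin. By (3) and (7), their Jacobian in $(s,t)$ is invertible there. Hensel's lemma gives a unique solution $(s,t)=\sigma(\tilde s,\tilde t)$ of (8) with entries in the maximal ideal.

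The system (9) is defined over $\mathbb F_p[[\tilde s^{\,d}]]$. By uniqueness, the reduction of $\sigma$ modulo $\pi$ has entries in that ring. For $x,y\in\pi\mathcal O$ we have $|x^d-y^d|\le|\pi||x-y|$. This gives the Lipschitz bound.

**The new family.** Substitute $\sigma$ into all objects of level $k$. Let $Q$ be the polynomial of Lemma 3 for level $k+1$ and $\xi=\tilde\zeta$. Define
$$\tilde\Phi=H_m,\qquad\tilde\Psi=Q^{-1}\circ H_n.$$
Modulo $\pi$ we have $\tilde a\equiv ab^m$ and $\tilde b\equiv ab^n\tilde\zeta^{1-d}$. The reductions of $a$, $b$ and $\tilde\zeta^d$ are now units of $\mathbb F_p[[\tilde s^{\,d}]]$. Hence
$$\tilde a\,\tilde b^{\,j_{k+1}}\tilde\zeta\equiv U\cdot(\omega+\tilde s)^{j_{k+1}+1}\pmod\pi,$$
where $U$ is a unit with $\partial_{\tilde s}U=0$. By (S2), $\tilde X=(\tilde c,\tilde\zeta,\tilde\Phi,\tilde\Psi)$ satisfies (3).

**The identities.** From (1), (4), (6), (7) and (8) we obtain
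$$\begin{aligned}
\Phi(g(\lambda z))-\Phi(c)&=\nu^j\tilde P(z),\\
\Phi(\psi^m(\lambda z))-\Phi(c)&=\nu^j\tilde\alpha\,\big(\tilde\Phi(z)-\tilde\Phi(\tilde c)\big),\\
\Phi(\psi^n(\lambda z))-\Phi(c)&=\nu^j\big(\tilde P(\tilde\zeta)+d\tilde\nu H_n(z)\big)=\nu^j\tilde P(\tilde\psi(z)).
\end{aligned}$$
Since $\Phi$ is injective on $\mathbb D$, these give (5). ∎

### 4.4 The limit parameter

Starting from $X_0$, the construction gives families $X_k$ and substitutions $\sigma_k$. By the Lipschitz bound, the limits
$$\theta_k=\lim_{l\to\infty}\sigma_k\circ\cdots\circ\sigma_l(0,0)\in\Omega$$
exist, and $\theta_k=\sigma_k(\theta_{k+1})$. From now on, $c_k,\Phi_k,g_k,\psi_k$ denote the specializations at $\theta_k$, and $f\in K[z]$ is the specialization at $\theta_0$. It has the form required in Theorem 2.

Put $f_k(z)=\beta_k^{-1}f(\beta_kz)$. Define positive integers by
$$u_0=u_0'=1,\qquad u_{k+1}=u_k+m_ku_k',\qquad u'_{k+1}=u_k+n_ku'_k.$$
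Induction using (5) gives
$$f_k^{u_k}=g_k\ \text{ on }\Delta_k,\qquad f_k^{u_k'}\circ\psi_k=\mathrm{id}\ \text{ on }\mathbb D.\tag{10}$$
The contraction $\psi_k$ has a fixed point $y_k\in\mathbb D$. By (10), $\beta_ky_k$ is a repelling periodic point of $f$. These points tend to $0$, so
$$0\in J(f).\tag{11}$$

The next lemma uses the finiteness of the residue field.

**Lemma 5.** *For each $N\ge1$ there is a positive multiple $q$ of $q_0$ such that, for all large $k$,*
$$c_{k+q}\equiv c_k,\qquad\Phi_{k+q}\equiv\Phi_k\pmod{\pi^N}.$$

*Proof.* For large $k$ the scheme is periodic and $P_{k+1}\equiv z^d\pmod{d\pi^N}$. We claim that, for such $k$, the classes of $X_{k+1}$ and $\sigma_k$ modulo $\mathfrak M^N$ depend only on $k\bmod q_0$ and on $X_k\bmod\mathfrak M^N$.

By (G3), this is true of $z_i$, $\Theta_i$, $H_i$, $\Lambda$ and $\omega$. It is then true of $Q$ and of the system (8). Uniqueness in Hensel's lemma over $R/\mathfrak M^N$ shows that it is true of $\sigma_k$. Substitution by $\sigma_k$ carries $\mathfrak M^N$ into $\mathfrak M^N$, so it is true of $X_{k+1}$.

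There are finitely many pairs $(k\bmod q_0,\ X_k\bmod\mathfrak M^N)$. Hence $X_k$ and $\sigma_k$ are eventually periodic modulo $\mathfrak M^N$, with a period $q$ divisible by $q_0$. For large $k$ it follows that
$$\|\theta_{k+q}-\theta_k\|\le\max\big(|\pi|^N,\ |\pi|\,\|\theta_{k+q+1}-\theta_{k+1}\|\big).$$
Iterating gives $\|\theta_{k+q}-\theta_k\|\le|\pi|^N$. Now specialize $X_k$ and $X_{k+q}$. ∎

## 5. Proof of Theorem 2

By (S4), there is a progression $\mathcal I=\{k_1,k_1+q_0,\dots\}$, with $k_1\ge1$ and inside the periodic range, on which $m_k\ge1$ and $A_k<d\,v(d)$. For $k\in\mathcal I$, the objects
$$\alpha=\alpha_k,\qquad\Delta=\Delta_k,\qquad\rho=\beta_{k+q_0}/\beta_k$$
do not depend on $k$, and $|c_k|=1$ by (3). Put
$$r=|\alpha|^{1/d}<1,\qquad\kappa=|d|/r<1,\qquad\eta=|d|\,r,\qquad\delta=|\rho|\,\eta.$$
Thus $r$ is the radius of $\Delta$.

**Step 1: local contraction.** Let $x,y\in\Delta$ with $|x-y|\le\eta$. By (2) and the binomial formula,
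$$|P_k(x)-P_k(y)|\le\max\big(|d|r^{d-1}|x-y|,\ r^{d-2}|x-y|^2\big)=|d|r^{d-1}|x-y|.$$
Since $\Phi_k$ is an isometry, for $k\in\mathcal I$ we get
$$|g_k(x)-g_k(y)|\le\kappa|x-y|.\tag{12}$$

Fix an integer $L\ge1$ with $\kappa^L\le|\rho|$. Apply Lemma 5, and use (4) and the convergence $P_k\to z^d$. We obtain $k_0\in\mathcal I$ and a multiple $q$ of $q_0$ such that
$$\sup_\Delta|g_k-g_{k'}|\le\delta\qquad\text{for }k,k'\in\mathcal I,\ \ k,k'\ge k_0,\ \ k\equiv k'\ (\mathrm{mod}\ q).\tag{13}$$

**Step 2: a periodic approximate orbit.** Form a sequence of maps $h_0,h_1,\dots$ by concatenating, for $k=k_0,k_0+q_0,\dots$, the blocks
$$\underbrace{g_k,\dots,g_k}_{L-1},\ \rho^{-1}g_k.$$
Put $\Pi=Lq/q_0$. Each $h_i$ maps $\Delta$ onto a disk containing $\mathbb D$. Pull $\mathbb D$ back successively through $h_{\Pi-1},\dots,h_0$. This gives a closed disk $B\subset\Delta$ that $h=h_{\Pi-1}\circ\cdots\circ h_0$ maps onto $\mathbb D$, with all intermediate images in $\Delta$.

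The disk $B\subset\mathbb D$ has radius less than $1$, so $h-\mathrm{id}$ also maps $B$ onto $\mathbb D$. Hence $h$ has a fixed point $x_0\in B$. Put $x_{i+1}=h_i(x_i)$ for $0\le i<\Pi$, and extend the sequence $(x_i)$ with period $\Pi$. All $x_i$ lie in $\Delta$. By (13), the error $|h_i(x_i)-x_{i+1}|$ is at most $\delta/|\rho|$ at the last map of a block, and at most $\delta$ at every other map.

**Step 3: a disk follows this sequence.** Suppose that $|y-x_i|\le\eta$ at the start of a block. By (12), after $l\le L-1$ steps its image is within $\max(\kappa^l\eta,\delta)\le\eta$ of $x_{i+l}$. In particular it is still in $\Delta$. After the last step its distance to $x_{i+L}$ is at most
$$|\rho|^{-1}\max(\kappa^L\eta,\delta)\le\eta.$$
So the whole disk $\{|y-x_0|\le\eta\}$ stays in $\Delta$ under all the compositions $h_i\circ\cdots\circ h_0$.

By (10), each block is realized by an iterate of $f$:
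$$f^{Lu_k}(\beta_ky)=\beta_{k+q_0}\cdot\rho^{-1}g_k^L(y).$$
Put $B_L=\beta_{k_0}\{|y-x_0|\le\eta\}$ and $V_k=\beta_k\Delta$. Define $\tau_{k_0}=0$ and $\tau_{k+q_0}=\tau_k+Lu_k$. We have shown that
$$f^{\tau_k}(B_L)\subset V_k\qquad(k\in\mathcal I,\ k\ge k_0).$$
The disks $V_k$ shrink to $0$. By (11) and Lemma 1, every point of $B_L$ lies in a wandering domain.

**Step 4: different $L$ give different grand orbits.** We first show that $f^i(V_k)\cap V_k=\emptyset$ for $0<i<u_k$. Otherwise the two disks are nested. The inclusion $f^i(V_k)\subset V_k$ would give $V_k\subset\mathcal K(f)$, contrary to (11). The other inclusion would give $0\in f^i(V_k)$. Then $f^{u_k}$ would have degree at least $d^2$ on $V_k$, contrary to (10).

Now let $x\in B_L$. During the time interval $[\tau_k,\tau_{k+q_0})$, its orbit therefore visits $V_k$ only at the times $\tau_k+lu_k$ with $0\le l<L$. At such a time it is at a point $\beta_ky$ with $|g_k(y)|<1$. Hence
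$$1=|g_k(y)-c_k|=|y|^d/|\alpha|.$$
So $|y|=r$, and this point is not in $V_{k+q_0}$. It follows that $\tau_k$ is the first time at which the orbit of $x$ enters $V_k$.

No disk $W(\cdot)$ contains $0$, so the absolute value is constant on each of them. The grand orbit of the Fatou component of $x$ therefore determines the sequence of positive numbers $|f^n(x)|$, up to a shift and finitely many terms. Hence it determines $L=(\tau_{k+q_0}-\tau_k)/u_k$, computed for large $k$. Every sufficiently large $L$ is allowed, so there are infinitely many grand orbits.

This proves Theorem 2, and with it Theorem A. ∎

## 6. Proof of Theorem B

The notation of this section is independent of Sections 3–5. Let $K=\mathbb F_p((T))$, $\mathcal O=\mathbb F_p[[T]]$ and $v(T)=1$. Fix a power $q\ge8$ of $p$, and put $\gamma=1/T$.

A *ball of depth $i$* is a coset of $T^i\mathcal O$ in $\mathcal O$. A point is *good* if it lies in $\mathcal O\setminus T^q\mathcal O$.

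### 6.1 A family of polynomials

Consider the following finitely many disjoint disks $a+\mu_a\mathbb D$, each with a model map $F_a(s,y)$.

| centre $a$ | $\mu_a$ | $F_a(s,y)$ |
|---|---|---|
| each nonzero $a\in\mathbb F_p[T]$ of degree $<q$ | $T^q$ | $y$ |
| $0$ | $T^q$ | $\gamma+y^q$ |
| $\gamma$ | $T$ | $\gamma+y$ |
| $\gamma+1$ | $T^q$ | $y+s$ |

**Lemma 6.** *There is $f_s(z)\in K[s,z]$ such that, for every centre $a$,*
$$f_s(a+\mu_ay)-F_a(s,y)\in T^{q+1}y^{4q}\mathcal O[s,y].$$

*Proof.* Fix $a$ and put
$$C_a(z)=\prod_{b\ne a}\Big(\frac{z-b}{a-b}\Big)^{N_b},$$
where $b$ runs over the other centres and $N_b\ge1$. Then $C_a(a+\mu_ay)\in1+Ty\mathcal O[y]$.

At $z=b+\mu_by$, the linear factor indexed by $b$ lies in $Ty\mathcal O[y]$. Every factor indexed by a centre $b'$ with $|a-b'|\ge|a-b|$ lies in $\mathcal O[y]$. So we can choose the $N_b$, in order of increasing $|a-b|$, so large that $C_a(b+\mu_by)\in Ty\mathcal O[y]$ for all $b\ne a$.

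Since the characteristic is $p$, the polynomial
$$f_s(z)=\sum_aC_a(z)^{p^N}F_a\Big(s,\frac{z-a}{\mu_a}\Big)$$
has the required property for large $N$. ∎

For every $s\in\mathcal O$, the critical point $0$ maps to the fixed point $\gamma$, whose multiplier is $1/T$. Thus $\deg f_s\ge2$ and $0\in J(f_s)$.

We need two estimates. Let $s,s'\in\mathcal O$. If $z$ is good, then $f_s(z)\in\mathcal O$. For such $z$ and any $z'\in\mathbb C_K$, the first row of the table gives
$$q\le v(z-z')\le v(s-s')\quad\Longrightarrow\quad v\big(f_s(z)-f_{s'}(z')\big)=v(z-z')-q.\tag{14}$$

The second estimate describes a passage near $0$. For $n\ge1$ and $u\in\mathbb D$, put
$$x_n(u)=T^{q+n}(1+Tu),\qquad G_n(s,u)=f_s^{qn+2}(x_n(u)).$$
By the second row,
$$f_s(x_n(u))=\gamma+T^{qn}(1+T^qY),\qquad Y\in u^q+T^{3qn+1}\mathcal O[s,u].$$
By the third row, for $i\ge1$ the map $f_s$ sends $\gamma+T^i(1+T^qZ)$ to $\gamma+T^{i-1}(1+T^qZ')$ with $Z'\in Z+T\mathcal O[s,Z]$. Apply this $qn$ times and then use the fourth row. This gives $G_n\in s+Y+T\mathcal O[s,Y]$. Consequently
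$$G_n(s,u)-G_n(s',u')=(s-s')+(u-u')^q+\varepsilon,\tag{15}$$
where
$$v(\varepsilon)\ge1+\min\{v(s-s'),\ q\,v(u-u'),\ 3qn+v(u-u')\}.$$

### 6.2 Choice of the parameter

Define
$$h_k=2^kq,\qquad R_k=(q-1)h_k+1,\qquad n_0=q,\qquad n_{k+1}=(q-2)h_k-2q.$$
Then $n_k\ge h_k$, and
$$qn_k\ge R_k,\qquad R_{k+1}=q(h_k+1)+(q+n_{k+1}+1)\le2R_k.\tag{16}$$

**Lemma 7.** *There are nested balls $S_k$ of depth $R_k$ and maps $u_k:S_k\to\mathcal O$ with the following properties.*

1. *$v(u_k(s)-u_k(s'))=v(s-s')-R_k$ for $s,s'\in S_k$.*
2. *For $s\in S_{k+1}$, the points $z_i(s)=f_s^i\big(G_{n_k}(s,u_k(s))\big)$ are good for $0\le i\le h_k$, and $z_{h_k+1}(s)=x_{n_{k+1}}(u_{k+1}(s))$.*

*Proof.* An isometry of a compact metric space into itself is onto. So if a map from a ball of depth $i$ to $\mathcal O$ lowers the valuations of all differences by exactly $l$, it is a bijection onto a ball of depth $i-l$. We use this twice below.

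Take $S_0=T^{R_0}\mathcal O$ and $u_0(s)=s/T^{R_0}$. Suppose that $S_k$ and $u_k$ are given, and write $h=h_k$ and $R=R_k$.

We have $ql<R+l$ for integers $l\le h$, and $ql>R+l$ for $l>h$. So if $s,s'\in S_k$ and $v(s-s')=R+l$, then (15) and (16) give
$$v(z_0(s)-z_0(s'))=\min(ql,R+l).$$

We construct nested balls $S^{(i)}$ of depth $R+i$, for $0\le i\le h$, on which $z_0,\dots,z_{i-1}$ are good. Start with $S^{(0)}=S_k$. On $S^{(i)}$ we have $l\ge i$, hence $\min(ql,R+l)\ge qi$. Applying (14) $i$ times gives
$$v(z_i(s)-z_i(s'))=\min(ql,R+l)-qi.\tag{17}$$
If $i<h$, this is $0$ for $l=i$ and at least $q$ for $l>i$. So $z_i\bmod T^q$ is constant on each of the $p$ sub-balls of depth $R+i+1$, and the $p$ values are distinct. At least one value is nonzero. Take the corresponding sub-ball as $S^{(i+1)}$.

Now take any sub-ball of $S^{(h)}$ of depth $R+h+1=qh+2$. By (17), on this ball $z_h$ lowers the valuations of differences by exactly $qh$. Its image is a ball of depth $2$, which contains a ball of depth $q$ consisting of good points. The preimage of the latter is a ball $S'$ of depth $q(h+1)$.

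By (14), on $S'$ the map $z_{h+1}$ lowers the valuations of differences by exactly $q(h+1)$. It therefore maps $S'$ onto $\mathcal O$. Let $S_{k+1}\subset S'$ be the preimage of $x_{n_{k+1}}(\mathcal O)$, and put $u_{k+1}=x_{n_{k+1}}^{-1}\circ z_{h+1}$. By (16), $S_{k+1}$ has depth $R_{k+1}$ and property 1 holds. ∎

### 6.3 The wandering disk

Let $s\in\bigcap_kS_k$ and $f=f_s\in K[z]$. Consider the disks
$$B_k=\{x_{n_k}(u):u\in\mathbb C_K,\ v(u-u_k(s))\ge R_k\}.$$
Let $x=x_{n_k}(u)\in B_k$, and use the points $z_i(s)$ of Lemma 7 for this $k$. By (15) with $s'=s$, and by (16),
$$v\big(G_{n_k}(s,u)-z_0(s)\big)\ge\min(qR_k,\ 3qn_k+R_k)\ge4R_k\ge2R_{k+1}.$$
Apply (14) $h_k+1$ times along the good points $z_0(s),\dots,z_{h_k}(s)$. This gives
$$v\big(f^{qn_k+h_k+3}(x)-x_{n_{k+1}}(u_{k+1}(s))\big)\ge2R_{k+1}-q(h_k+1)=R_{k+1}+(q+n_{k+1}+1).$$
In other words, $f^{qn_k+h_k+3}(B_k)\subset B_{k+1}$.

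Since $n_k\to\infty$, the disks $B_k$ tend to $0\in J(f)$. By Lemma 1, the point $x_{n_0}(u_0(s))\in B_0\cap K$ lies in a wandering domain. This proves Theorem B. ∎

Every non-archimedean local field is a finite extension of $\mathbb Q_p$ or of $\mathbb F_p((T))$. Theorems A and B therefore give a counterexample to the conjecture over each of them.

## References

1. R. L. Benedetto, *p-adic dynamics and Sullivan's no wandering domains theorem*, Compositio Math. 122 (2000).
2. R. L. Benedetto, *Examples of wandering domains in p-adic polynomial dynamics*, C. R. Math. Acad. Sci. Paris 335 (2002).
3. R. L. Benedetto, *Wandering domains in non-archimedean polynomial dynamics*, Bull. London Math. Soc. 38 (2006).
4. R. L. Benedetto, *Dynamics in One Non-Archimedean Variable*, Grad. Stud. Math. 198, Amer. Math. Soc., 2019.
5. R. L. Benedetto et al., *Current trends and open problems in arithmetic dynamics*, Bull. Amer. Math. Soc. 56 (2019); arXiv:1806.04980.
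6. A. Fan, S. Fan, L. Liao, Y. Wang, *On minimal decomposition of p-adic homographic dynamical systems*, Adv. Math. 257 (2014).
7. S. Fan, L. Liao, H. Nie, Y. Wang, *Julia sets and dynamics of p-adic sub-hyperbolic rational maps*, arXiv:2111.01579.
8. G. Fernández Lamilla, *Wandering Fatou components on p-adic polynomial dynamics*, arXiv:math/0503720.
9. M. Lyubich, J. Milnor, *The Fibonacci unimodal map*, J. Amer. Math. Soc. 6 (1993).
10. V. Nopal-Coello, *Wandering domains for non-archimedean quadratic rational functions*, arXiv:2404.14614.
11. J. Rivera-Letelier, *Dynamique des fonctions rationnelles sur des corps locaux*, Astérisque 287 (2003).
12. J. Rivera-Letelier, *Wild recurrent critical points*, J. London Math. Soc. 72 (2005); arXiv:math/0406417.
13. J. Rivera-Letelier, *Irrational Fatou components in non-Archimedean dynamics*, arXiv:2505.09383.
14. E. Trucco, *Wandering Fatou components and algebraic Julia sets*, Bull. Soc. Math. France 142 (2014).
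15. E. Trucco, *On Fibonacci polynomials and wandering domains*, Bull. London Math. Soc. 47 (2015).
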